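# A Hopf–Rinow theorem for the Camassa–Holm equation, and well-posedness of the peakon Hamilton–Jacobi equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Camassa–Holm equation is the geodesic equation of the right-invariant $H^1$ metric on the diffeomorphism group of the line or circle. This metric is neither geodesically nor metrically complete. We prove that nevertheless any two diffeomorphisms are joined by a shortest geodesic, and that every minimizer of the relaxed least action problem is as smooth as its endpoints. In particular, the exponential map is surjective. The proof combines a Harnack inequality across characteristics with the fact that least-action peakons do not collide. We also prove that the $N$-peakon Hamilton–Jacobi equation has a unique global viscosity solution for every $N$, with an optimal Hölder exponent and a Hölder constant independent of $N$.

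## 1. Introduction

Let $M=\mathbb R$ or $M=\mathbb R/\ell\mathbb Z$. Functions on the circle are regarded as periodic functions on $\mathbb R$. Put $\|u\|^2=\int_M(u^2+u_x^2)\,dx$, and let $G$ be the Green function of $1-\partial_x^2$ on $M$. The Camassa–Holm equation [CH] is

$$u_t+uu_x+P_x=0,\qquad P=G*\big(u^2+\tfrac12u_x^2\big).\tag{CH}$$

It is the Euler–Lagrange equation of the action

$$A(u)=\int_0^1\|u(t)\|^2\,dt$$

for flows $\dot\varphi=u\circ\varphi$ with fixed endpoints [Mi, Ko]. If only the positions of $N$ particles on the line are prescribed, the extremals are the multipeakons. The corresponding Hamilton–Jacobi equation is

$$w_t+\tfrac12\sum_{i,j=1}^Ne^{-|x_i-x_j|}\,\partial_iw\,\partial_jw=0\quad\text{in }\mathbb R^N\times(0,T),\qquad w(\cdot,0)=g.\tag{HJ}$$

Cieślak, Siemianowski and Święch [CSS] proposed to study Camassa–Holm dynamics through (HJ) and its least action problem. We solve the least action problem for every $N$ and for the full equation.

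### Previous results

**The two-point problem.** Can any two configurations be joined by a solution, and by one of least action? For ideal fluids this is the hydrodynamical Hopf–Rinow problem. Minimizers can fail to exist in three dimensions [Sh], and both questions are open in two dimensions [KMS, DHM].

For (CH), smooth solutions can break in finite time [CE], so the classical Hopf–Rinow argument does not apply. To my knowledge, the best results were the following.

- Constantin and Kolev [CK] solved the problem on the circle for configurations close to each other in a smooth topology. Gallouët and Vialard [GV] showed that smooth solutions minimize for a short time, which depends on higher derivatives.
- Di Marino, Natale, Tahraoui and Vialard [DNTV] noted that existence of minimizers was unknown beyond this time. On an interval they constructed relaxed minimizers among monotone maps, which may a priori have jumps and flat parts. Another relaxation is studied in [GNV].
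- Global results were known for complete Sobolev metrics, of order greater than $3/2$ [BV], and for the homogeneous $\dot H^1$ metric, whose geodesics are explicit [Len, BBM].
- For various metrics, a sufficiently regular geodesic, if one exists, inherits further regularity from its endpoints [CK, Br, He].

**The equation (HJ).** In [CSS] a continuous viscosity solution is constructed for $N=2$, and a lower semicontinuous one for $N\ge3$. Uniqueness is proved for short times and Lipschitz data. For Lipschitz data, Cieślak and Siemianowski [CS] proved Lipschitz continuity in time, and $\frac12$-Hölder continuity in space when $N=2$. Continuity for $N\ge3$, and global uniqueness for every $N\ge2$, were left open.

### New results

Let $\mathcal D$ be the group of increasing bi-Lipschitz maps $\psi:\mathbb R\to\mathbb R$ with $\psi-\mathrm{id}\in H^1(M)$. For $3/2<s\le\infty$, let $\mathcal D^s$ be the subgroup with $\psi-\mathrm{id}\in H^s(M)$. On the circle, the elements of $\mathcal D^s$ are the lifts of the orientation-preserving $H^s$ diffeomorphisms.

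A *Lipschitz solution* of (CH) is a distributional solution $u\in L^\infty(0,1;H^1\cap W^{1,\infty})$. Its energy is conserved (see §2).

Following [DNTV], a *generalized flow to $\psi$* is a pair $(u,\varphi)$ such that:

- $u\in L^2(0,1;H^1(M))$;
- for every $\xi\in\mathbb R$, the curve $\varphi(\cdot,\xi)$ is an absolutely continuous integral curve of $u$ from $\xi$ to $\psi(\xi)$;
- each $\varphi(t,\cdot)$ is nondecreasing and, on the circle, commutes with translation by $\ell$.

Particles are thus allowed to merge and split. Let $d(\psi)^2$ be the infimum of $A(u)$ over generalized flows to $\psi$.

**Theorem 1.** *Let $\psi\in\mathcal D$ satisfy $\Lambda^{-1}\le\psi'\le\Lambda$.*

*(a) The infimum $d(\psi)^2$ is attained.*

*(b) For every minimizer $(u,\varphi)$, the field $u$ is a Lipschitz solution of (CH) and $\varphi$ is its flow. Moreover $\|u(t)\|=d(\psi)$ and $|u_x|\le C\sqrt\Lambda$, where $C$ depends only on $M$ and an upper bound for $d(\psi)$.*

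*(c) If $\psi\in\mathcal D^s$ with $3/2<s\le\infty$, then every minimizer satisfies $\varphi\in C^1([0,1];\mathcal D^s)$ and $u\in C([0,1];H^s)\cap C^1([0,1];H^{s-1})$. If $\psi$ is $C^k$ with $k\ge1$, or real analytic, on an interval, then so are $\varphi(t,\cdot)$ and $\dot\varphi(t,\cdot)$.*

*(d) There is $R_0=R_0(M)>0$ such that every Lipschitz solution on $[0,1]$ with $\|u(0)\|\le R_0$ is the unique minimizer for its endpoint.*

Every piecewise $C^1$ curve in $\mathcal D^s$ starting at the identity is a generalized flow. Right invariance therefore gives the following.

**Corollary.** *For $3/2<s\le\infty$, any two points of $\mathcal D^s$ are joined by a length-minimizing $H^1$ geodesic in $\mathcal D^s$. In particular, the exponential map is onto $\mathcal D^s$.*

A circle diffeomorphism has the lifts $\psi+k\ell$, and $d(\psi+k\ell)\to\infty$ as $|k|\to\infty$ by (2.1) below. Hence any two smooth orientation-preserving circle diffeomorphisms are joined by infinitely many smooth geodesics, at least one of which is shortest.

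The main estimate holds for all solutions, minimizing or not. It says that the energy and the final configuration control the entire motion.

**Theorem 2.** *Let $u$ be a Lipschitz solution on $[0,1]$ with $\|u(0)\|\le R$. Let $\varphi$ be its flow and $\rho=\sqrt{\varphi_\xi(1,\cdot)}$. There is $C=C(M,R)$ such that, for every $t$ and almost every $\xi$,*

$$C^{-1}\le\frac{\sqrt{\varphi_\xi(t,\xi)}}{1-t+t\rho(\xi)}\le C,\qquad |u_x(t,\varphi(t,\xi))|\le C\max\{\rho(\xi),\rho(\xi)^{-1}\}.\tag{1.1}$$

To state the result on (HJ), call $(u,q)$ a *path* if $u\in L^2(0,1;H^1)$ and $q:[0,1]\to\mathbb R^N$ is absolutely continuous with $\dot q_i=u(t,q_i)$. For $M=\mathbb R$, let $d_N(y,x)^2$ be the infimum of $A(u)$ over paths from $y$ to $x$. As in [CSS], sub- and supersolutions of (HJ) are bounded and satisfy the corresponding inequality at $t=0$. A viscosity solution is both, and is therefore continuous.

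**Theorem 3.** *Let $N\ge1$ and $0<T\le\infty$. Let $g$ be bounded and continuous, and put $\omega=\sup g-\inf g$.*

*(a) Problem (HJ) has exactly one viscosity solution, namely*

$$w(x,t)=\min_y\Big\{g(y)+\frac{d_N(y,x)^2}{4t}\Big\}.\tag{1.2}$$

*Every continuous subsolution is at most $w$, and every lower semicontinuous supersolution is at least $w$.*

*(b) For $|x-x'|_1\le1$ and $0<t\le t'$,*

$$|w(x,t)-w(x',t)|\le12\sqrt{\omega/t}\;|x-x'|_1^{1/2},\qquad 0\le w(x,t)-w(x,t')\le\omega\,\frac{t'-t}{t}.$$

*(c) For every $N\ge2$, even with smooth $g$, the exponent $\frac12$ cannot be improved, and comparison can fail for subsolutions that are only upper semicontinuous.*

The variable $\sqrt{\varphi_\xi}$ used below goes back to [Len] and was applied to (CH) in [GV, Lee]. Multipeakons are treated as geodesics in [CGKM]. The central new ingredient is the identity (2.9).

## 2. The two-point estimate

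Put $\gamma=G(0)$. The function $G$ is the reproducing kernel of $H^1(M)$. It satisfies $0<G\le\gamma$ and $|G'|\le\min\{G,\frac12\}$, and $G'$ jumps by $-1$ at $0$. We use throughout the bounds

$$|u|\le\sqrt\gamma\,\|u\|,\qquad |u(x)-u(y)|\le\|u\|\,|x-y|^{1/2},\qquad |P_x|\le P\le\gamma\|u\|^2.\tag{2.1}$$

We need Theorem 2 with a small force acting on finitely many particles. A *forced solution* is a field $u\in L^\infty(0,1;H^1\cap W^{1,\infty})$, with flow $\varphi$, such that

$$u_t+uu_x+P_x=f,\qquad f(t,x)=\sum_{j=1}^NF_j(t)\,G\big(x-\varphi(t,a_j)\big).\tag{2.2}$$

Here the $F_j$ are continuous and the labels $a_j$ are distinct in $M$. Put $\eta=\sum_j\max_t|F_j(t)|$.

### Lagrangian equations

By (2.2), $u$ is Lipschitz in $(t,x)$. The map $(t,\xi)\mapsto(t,\varphi(t,\xi))$ is bi-Lipschitz. Set

$$U=u\circ\varphi,\qquad \Pi=P\circ\varphi,\qquad Q=P_x\circ\varphi,\qquad r=\sqrt{\varphi_\xi},\qquad\rho=r(1,\cdot).$$

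The chain rule gives $\ddot\varphi=\dot U=f\circ\varphi-Q$. The right side is Lipschitz in $\xi$, uniformly in $t$, so this equation can be differentiated weakly in $\xi$. Thus, for almost every $\xi$, the function $r(\cdot,\xi)$ is positive, lies in $W^{2,\infty}(0,1)$, and satisfies $r(0)=1$ and $u_x\circ\varphi=2\dot r/r$.

Since $P_{xx}=P-u^2-\frac12u_x^2$, we have

$$U_\xi=2r\dot r,\qquad \Pi_\xi=Qr^2,\qquad Q_\xi=(\Pi-U^2)r^2-2\dot r^2.\tag{2.3}$$

The differentiated equation is $\partial_t(2r\dot r)=(f_x\circ\varphi)r^2-Q_\xi$. It reduces to

$$\ddot r=Vr,\qquad V=\tfrac12\big(U^2-\Pi+f_x\circ\varphi\big).\tag{2.4}$$

If $f=0$, these equations give $\partial_t(U^2r^2+4\dot r^2)=\partial_\xi(U^3-2U\Pi)$. Hence $\|u(t)\|$ is constant for Lipschitz solutions.

For any $V\in L^2(0,1)$, let $S$ and $\hat S$ solve $\ddot y=Vy$ with

$$S(0)=0,\quad S'(0)=1,\qquad \hat S(1)=0,\quad \hat S'(1)=-1.$$

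Their Wronskian is constant, so we may define

$$\theta(V)=S(1)=\hat S(0).$$

By Picard iteration, $S$ and $\hat S$ are real analytic maps from $L^2(0,1)$ to $H^2(0,1)$, bounded on bounded sets. Multiplying the linearized equation for $S$ by $\hat S$ and integrating gives

$$D\theta(V)h=\int_0^1hS\hat S\,dt.\tag{2.5}$$

Now take $V=V(\cdot,\xi)$ from (2.4), and write $\theta(\xi)$ for the resulting value. Put $I(t)=\int_0^tr^{-2}\,d\tau$ and $I_1=I(1)$. Reduction of order gives, for almost every $\xi$,

$$S=rI,\qquad \hat S=\rho\,r\,(I_1-I),\qquad\theta=\rho I_1>0.\tag{2.6}$$

Consequently

$$r=\frac{\hat S+\rho S}{\theta}.\tag{2.7}$$

The energy controls $V$, and hence $S$ and $\hat S$. It remains to bound $\theta$ from below.

**Proposition 4.** *For each $R$ there are $\eta_0,c,C>0$, depending only on $M$ and $R$, such that every forced solution with $\sup_t\|u(t)\|\le R$ and $\eta\le\eta_0$ satisfies $\theta\ge c$ and (1.1).*

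The case $f=0$ is Theorem 2.

*Proof.* Assume $\eta\le1$. Then $|V|\le k^2$, where $k^2=\gamma R^2+1$. Let $J$ be any open interval of length $1$ on the line, or of length $\ell$ on the circle.

**Step 1: a Harnack inequality for $\theta$.** Between the forced labels, $\xi\mapsto V(\cdot,\xi)$ is Lipschitz into $L^2(0,1)$, and $f_{xx}=f$. By (2.3),

$$2V_\xi=4Ur\dot r+(f\circ\varphi-Q)r^2=r^{-2}\,\partial_t(Ur^4).\tag{2.8}$$

Insert (2.6) and (2.8) into (2.5) and integrate by parts. Since $I(I_1-I)$ vanishes at both endpoints,

$$\theta_\xi=\frac\rho2\int_0^1I(I_1-I)\,\partial_t(Ur^4)\,dt=\frac\rho2\int_0^1(2I-I_1)\,Ur^2\,dt.$$

Equivalently,

$$\boxed{\;\theta_\xi=\theta\int_0^1\Big(\frac{I(t)}{I_1}-\frac12\Big)\,u(t,\varphi)\,\varphi_\xi\,dt.\;}\tag{2.9}$$

We have $0\le I/I_1\le1$ and $|\varphi-\mathrm{id}|\le\sqrt\gamma R$. The substitution $x=\varphi(t,\xi)$ therefore gives

$$\int_J\frac{|\theta_\xi|}{\theta}\,d\xi\le\frac12\int_0^1\!\int_{\varphi(t,J)}|u|\,dx\,dt\le b:=\tfrac12\sqrt\gamma R\,\big(|J|+2\sqrt\gamma R\big).$$

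Here $\theta_\xi$ denotes the derivative away from the forced labels. At $a_j$ the potential $V$ jumps by $-F_j/2$. By (2.5), the jumps of $\theta$ in $J$ have total size at most $C\eta$. Gronwall's inequality yields

$$\theta(\xi)\ge e^{-b}\theta(\xi_0)-C\eta\tag{2.10}$$

for all unforced labels $\xi,\xi_0\in J$.

**Step 2: one good label.** We have $\int_Ju_x(0,\xi)^2\,d\xi\le R^2$. So we can choose an unforced label $\xi_0\in J$ at which (2.4) and (2.6) hold and $|\dot r(0)|\le R/\sqrt{|J|}$.

At this label, (2.4) gives $r\le B$ and $|\dot r|\le B$ on $[0,1]$, with $B=B(M,R)$. Thus $r(t)\le\rho+B(1-t)$, and

$$\theta(\xi_0)=\rho\int_0^1\frac{dt}{r^2}\ge\rho\int_0^1\frac{dt}{(\rho+Bt)^2}=\frac1{\rho+B}\ge\frac1{2B}.$$

If $\eta_0$ is small enough, (2.10) gives $\theta\ge c:=e^{-b}/(4B)$ on $J$. The interval $J$ was arbitrary.

**Step 3: conclusion.** Since $|V|\le k^2$, the time derivatives of $S$ and $\hat S$ are bounded by $C$. By (2.7),

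$$r\le C(1-t+t\rho),\qquad|\dot r|\le C(1+\rho).$$

Also $\ddot r\le k^2r$, so the maximum principle gives

$$r(t)\ge\frac{\sinh k(1-t)+\rho\sinh kt}{\sinh k}\ge\frac{k}{\sinh k}\,(1-t+t\rho).$$

Together with $u_x\circ\varphi=2\dot r/r$, these bounds prove (1.1). ∎

## 3. Least-action peakons do not collide

**Lemma 5.** *Suppose that $u^n\rightharpoonup u$ in $L^2(0,1;H^1)$ and $e^n\to0$ in $L^2(0,1)$. Let $\dot y^n=u^n(t,y^n)+e^n$, with $y^n(0)$ bounded. Then a subsequence of $y^n$ converges uniformly to an integral curve of $u$.*

*Proof.* By (2.1), $y^n$ is bounded in $H^1(0,1)$, so a subsequence converges uniformly to some $y$. We have

$$|u^n(t,y^n)-u^n(t,y)|\le\|u^n(t)\|\,|y^n-y|^{1/2}.$$

Moreover, $v\mapsto\int_0^tv(\tau,y(\tau))\,d\tau$ is a bounded linear functional on $L^2(0,1;H^1)$. So the integral equation passes to the limit. ∎

Let $\Omega=\{q_1<\dots<q_N\}$. On the circle we also require $q_N<q_{N+1}:=q_1+\ell$. The gaps are $\delta_i=q_{i+1}-q_i$. There are $N-1$ of them on the line and $N$ on the circle.

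**Proposition 6.** *Let $a,b\in\Omega$, and let $W(t,q)=\sum_j\lambda_j(q_j-y_j(t))^2$ with $\lambda_j\ge0$ and $y_j$ continuous. The functional*

$$A(u)+\int_0^1W(t,q(t))\,dt$$

*has a minimizer among paths in $\overline\Omega$ from $a$ to $b$. Every minimizer stays in $\Omega$ and has the form*

$$u(t,x)=\sum_jp_j(t)\,G(x-q_j(t)),\qquad p,q\in C^1.$$

*It is a forced solution with labels $a_j$ and forces $F_j=\lambda_j(q_j-y_j)$, and*

$$\sup_t\|u(t)\|\le\sqrt{A(u)}+\sqrt\gamma\,\eta.\tag{3.1}$$

*Proof.* The segment from $a$ to $b$ lies in $\Omega$ and has finite cost. Lemma 5 and weak lower semicontinuity give a minimizer.

**Step 1: unfolding the collisions.** For $q\in\Omega$, the field of least norm with $u(q_i)=v_i$ solves $u_{xx}=u$ away from the particles. Computing gap by gap, its squared norm is

$$\frac12\sum_i\Big[\coth\frac{\delta_i}2\,(v_{i+1}-v_i)^2+\tanh\frac{\delta_i}2\,(v_{i+1}+v_i)^2\Big]+\chi\,(v_1^2+v_N^2).\tag{3.2}$$

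On the line $\chi=1$. On the circle $\chi=0$ and $v_{N+1}=v_1$. For $q\in\overline\Omega$ and consistent values $v_i$, the same formula holds with the zero gaps omitted.

Put $\delta_i=s_i^2$, allowing either sign of $s_i$. The variables $z=(q_1,s)$ range over the manifold

$$\Sigma=\mathbb R\times\mathbb R^{N-1}\ \text{ on the line},\qquad \Sigma=\mathbb R\times\{s\in\mathbb R^N:|s|^2=\ell\}\ \text{ on the circle}.$$

Define $\pi:\Sigma\to\overline\Omega$ by $q_i=q_1+\sum_{j<i}s_j^2$. In these variables (3.2) becomes

$$|\dot z|^2=\sum_i\Big[2s_i^2\coth\frac{s_i^2}2\;\dot s_i^2+\frac12\tanh\frac{s_i^2}2\;(\dot q_{i+1}+\dot q_i)^2\Big]+\chi\,(\dot q_1^2+\dot q_N^2).$$

The function $2s^2\coth(s^2/2)$ extends smoothly to $s=0$ and is at least $4$. If $\dot s=0$, the remaining terms are a positive multiple of $\dot q_1^2$. So this is a smooth Riemannian metric on all of $\Sigma$. Each reflection $s_i\mapsto-s_i$ preserves both the metric and $\pi$.

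Every $H^1$ curve $z$ in $\Sigma$ gives a path $q=\pi(z)$, with $u$ the interpolating field of least norm. The values are consistent, because $\dot q_{i+1}-\dot q_i=2s_i\dot s_i$. Also $\dot s_i=0$ almost everywhere on $\{s_i=0\}$, so $\|u\|^2=|\dot z|^2$ almost everywhere.

Conversely, every path in $\overline\Omega$ lifts to an $H^1$ curve with $s_i=\sqrt{\delta_i}$. Indeed, (2.1) gives

$$\Big|\frac d{dt}\sqrt{\delta_i+\varepsilon}\Big|\le\frac12\|u\|\qquad\text{for every }\varepsilon>0.\tag{3.3}$$

It follows that a minimizer uses the field of least norm, and that its lift minimizes

$$\int_0^1\big(|\dot z|^2+W(t,\pi z)\big)\,dt$$

among all curves in $\Sigma$ with the same endpoints. The lift is therefore a $C^2$ solution of the Euler–Lagrange equation. This is a second-order ODE whose right side is continuous in $t$ and locally Lipschitz in $(z,\dot z)$.

**Step 2: no collisions.** Suppose $s_i(t_0)=0$. Then $0<t_0<1$, and $s_i\ge0$ forces $\dot s_i(t_0)=0$. The curve reflected in $s_i$ solves the same ODE with the same data at $t_0$. By uniqueness $s_i\equiv0$, which contradicts $a\in\Omega$.

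**Step 3: the equation.** In $\Omega$ the matrix $K(q)=(G(q_i-q_j))_{i,j}$ is positive definite. The field of least norm is $u=\sum_jp_jG(\cdot-q_j)$ with $\dot q=Kp$, and $\|u\|^2=Kp\cdot p$. The Euler–Lagrange equations read

$$\dot q=Kp,\qquad\dot p_i=-p_i\sum_{j\ne i}p_jG'(q_i-q_j)+F_i.$$

They give $\frac d{dt}\frac12\|u\|^2=F\cdot\dot q$, which is at most $\eta\sqrt\gamma\|u\|$ in absolute value. This implies (3.1).

To check (2.2), put $\mathcal R=u_t+uu_x+P_x-f$. Away from the particles we have $u_{xx}=u$, and hence

$$\mathcal R_{xx}=\mathcal R,\qquad \mathcal R_x=u_{tx}+\tfrac12u_x^2+P-f_x.$$

At $q_i$ the jumps are

$$[\mathcal R]=p_i\big(\dot q_i-u(q_i)\big)=0,\qquad[\mathcal R_x]=-\dot p_i-p_i\sum_{j\ne i}p_jG'(q_i-q_j)+F_i=0.$$

So $\mathcal R$ is a bounded solution of $\mathcal R_{xx}=\mathcal R$ on $\mathbb R$, and it vanishes. ∎

**Lemma 7.** *In Proposition 6, suppose $b_j=\psi(a_j)$, where $\psi\in\mathcal D$ and $\Lambda^{-1}\le\psi'\le\Lambda$. If a minimizer satisfies $\sup_t\|u(t)\|\le R$ and $\eta\le\eta_0(M,R)$, then*

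$$|u_x|\le C(M,R)\sqrt\Lambda .$$

*The constant does not depend on $N$ or on the labels.*

*Proof.* Let $J$ be a component of the complement of the labels in $\mathbb R$, with the labels repeated periodically on the circle.

If $|J|\ge1+2\sqrt\gamma R$, then $\varphi(t,J)$ always has length at least $1$. On this interval $u_{xx}=u$, so $|u_x|\le3\sup|u|$.

If $J$ is shorter, we use

$$\partial_\xi\log\rho^2=\int_0^1(u_{xx}\circ\varphi)\,\varphi_\xi\,dt=\int_0^1(u\circ\varphi)\,\varphi_\xi\,dt.$$

Substituting $x=\varphi(t,\xi)$ shows that the oscillation of $\log\rho^2$ on $J$ is at most $C$. The mean of $\rho^2$ over $J$ equals the mean of $\psi'$. Hence $(C\Lambda)^{-1}\le\rho^2\le C\Lambda$ on $J$, and Proposition 4 gives the claim. ∎

## 4. Proof of Theorem 1

Fix distinct points $\xi_1,\xi_2,\dots$ that are dense in $\mathbb R$, or in $[0,\ell)$ on the circle. An *ordered $N$-path* is a path that carries $\xi_j$ to $\psi(\xi_j)$ for $j\le N$, and that stays in $\overline\Omega$ when these labels are listed in increasing order.

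**Lemma 8.** *Let $(u^N,q^N)$ be ordered $N$-paths with bounded action. There is a generalized flow $(u,\varphi)$ to $\psi$ such that, along a subsequence, $u^N\rightharpoonup u$ and $q_j^N\to\varphi(\cdot,\xi_j)$ uniformly for every $j$.*

*Proof.* Lemma 5 and a diagonal argument give $u$ and ordered integral curves $\varphi(\cdot,\xi_j)$. On the circle, extend this family by translation. For any other $\xi$, define $\varphi(t,\xi)$ as the limit of these curves as their labels decrease to $\xi$. This is an integral curve by Lemma 5. It has the correct endpoints because $\psi$ is continuous. ∎

### (a) Existence

The flow $\mathrm{id}+t(\psi-\mathrm{id})$ has finite action. Take a minimizing sequence, restrict its $N$-th term to the first $N$ labels, and apply Lemma 8. The limit is a minimizer by weak lower semicontinuity.

### (b) Every minimizer is a Lipschitz solution

Let $(u^*,\varphi^*)$ be any minimizer. Put $d=d(\psi)$ and $y_j=\varphi^*(\cdot,\xi_j)$. By Proposition 6, there is an ordered $N$-path $(u^N,q^N)$ minimizing

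$$A(u)+\sum_{j\le N}2^{-j}\int_0^1(q_j-y_j)^2\,dt.$$

The competitor $(u^*,y)$ shows that the minimum is at most $d^2$.

Pass to the subsequence and limit $(u,\varphi)$ given by Lemma 8. Then

$$d^2\le A(u)\le\liminf A(u^N)\le\limsup A(u^N)\le d^2.$$

So $u^N\to u$ strongly in $L^2(0,1;H^1)$, and the penalty tends to zero. It follows that $\varphi(\cdot,\xi_j)=y_j$, and that $q_j^N\to y_j$ uniformly for each $j$. Since $|q_j^N-y_j|\le2\sqrt\gamma\,d$, dominated convergence gives

$$\eta_N=\sum_{j\le N}2^{-j}\max_t|q_j^N-y_j|\longrightarrow0.$$

By (3.1), $\sup_t\|u^N(t)\|\le d+1$ for large $N$. Lemma 7 then gives $|u^N_x|\le C\sqrt\Lambda$. The limit $u$ inherits both bounds. In (2.2) the forces tend to zero, and the quadratic terms converge in $L^1$. Thus $u$ is a Lipschitz solution of (CH).

Integral curves of $u$ are unique, so $\varphi$ is its bi-Lipschitz flow. The monotone map $\varphi^*(t,\cdot)$ agrees with the continuous map $\varphi(t,\cdot)$ on a dense set, so $\varphi^*=\varphi$. For almost every $t$, the fields $u^*(t)$ and $u(t)$ agree at all the points $y_j(t)$, which are dense in $M$. Hence $u^*=u$. Conservation of energy gives $\|u(t)\|=d$.

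### (c) Higher regularity

We treat (2.3), with $f=0$, as an ODE in the label $\xi$. Define

$$X=H^1(0,1)\times L^2(0,1)\times L^2(0,1),\qquad Z(\xi)=(U,\Pi,Q)(\cdot,\xi)\in X.$$

Since $\dot U=-Q$, the map $Z$ is Lipschitz. It lies in $L^2(M;X)$ by Fubini's theorem. On the line it therefore tends to $0$ at infinity.

Let $\mathcal O\subset X$ be the open set on which $\theta\big(\frac12(U^2-\Pi)\big)>0$. It contains $0$. By Proposition 4, it also contains the closure of the range of $Z$, which is compact.

By (2.7),

$$r=\alpha(Z)+\rho\,\beta(Z),$$

where $\alpha=\hat S/\theta$ and $\beta=S/\theta$ are analytic maps from $\mathcal O$ to $H^2(0,1)$. Substituting into (2.3) gives

$$Z_\xi=\Phi_0(Z)+(\rho-1)\Phi_1(Z)+(\rho-1)^2\Phi_2(Z),\qquad\rho=\sqrt{\psi'},\tag{4.1}$$

with analytic maps $\Phi_m:\mathcal O\to X$. We have $\Phi_0(0)=0$, because $\alpha(0)+\beta(0)\equiv1$.

If $\psi$ is $C^k$ on an interval, then (4.1) shows inductively that $Z$ is $C^k$ there. If $\psi$ is analytic, so is $Z$, by the existence and uniqueness theorem for analytic ODEs in Banach spaces. Evaluation at time $t$ is continuous on $H^1(0,1)$. So $U(t,\cdot)$ and $\varphi(t,\cdot)=\mathrm{id}+\int_0^tU$ have the same regularity.

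Now let $\psi\in\mathcal D^s$ with $s<\infty$, so that $\rho-1\in H^{s-1}$. Suppose $Z\in H^k(M;X)$ for an integer $k\ge0$. All derivatives of $\Phi_m$ are bounded on the range of $Z$, so the chain rule gives

$$\Phi_m(Z)-\Phi_m(0)\in H^k\cap L^\infty.$$

If $k\le s-1$, then (4.1) gives $Z\in H^{k+1}$. Starting from $k=0$, we reach $Z\in H^{\lfloor s\rfloor}$.

Since $\lfloor s\rfloor>s-1$, we now have $\Phi_m(Z)-\Phi_m(0)\in H^{s-1}$. Multiplication is bounded on $H^{s-1}$ because $s-1>\frac12$. One more use of (4.1) gives $Z\in H^s(M;X)$. In particular,

$$U\in H^1(0,1;H^s)\subset C([0,1];H^s),$$

so $\varphi\in C^1([0,1];\mathcal D^s)$.

Inversion in $\mathcal D^s$ and composition $H^s\times\mathcal D^s\to H^s$ are continuous [IKT]. Hence $u=U\circ\varphi^{-1}\in C([0,1];H^s)$, and (CH) gives $u_t\in C([0,1];H^{s-1})$. The case $s=\infty$ follows by taking all finite $s$.

### (d) Uniqueness at small energy

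Let $u$ be a Lipschitz solution with $\|u(0)\|\le R\le1$. Let $\tilde u$ be any minimizer with the same endpoint. By (b), $\tilde u$ is also a Lipschitz solution with norm at most $R$. Below, $\delta$ denotes the difference of corresponding quantities, and constants depend only on $M$.

Set

$$\Delta=\operatorname*{ess\,sup}_{t,\xi}\Big(|\delta U|+\frac{|\delta\dot r|}{1+\rho}\Big)<\infty.$$

Integrating in time gives $|\delta\varphi|\le\Delta$ and $|\delta r|\le(1+\rho)\Delta$. By (1.1), also $|\delta(Ur)|\le C(1+\rho)\Delta$.

On both the line and the circle,

$$\Pi(t,\xi)=\frac12\int_{\mathbb R}e^{-|\varphi(t,\xi)-\varphi(t,\zeta)|}\,\big(U^2r^2+2\dot r^2\big)(t,\zeta)\,d\zeta.$$

The formula for $Q$ has the additional factor $\operatorname{sgn}(\zeta-\xi)$. Since $|\varphi-\mathrm{id}|\le C$, the kernel is comparable to $e^{-|\xi-\zeta|}$. The kernels of the two solutions differ by at most $C\Delta e^{-|\xi-\zeta|}$.

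For the measure $d\mu=e^{-|\xi-\zeta|}d\zeta$, both solutions satisfy

$$\int(U^2r^2+2\dot r^2)\,d\mu\le C\Pi\le CR^2,\qquad\int(1+\rho)^2\,d\mu\le C.$$

The Cauchy–Schwarz inequality now gives

$$|\delta\Pi|+|\delta Q|+|\delta V|\le CR\Delta.$$

A function $y$ that vanishes at $0$ and $1$ satisfies $\sup|\dot y|\le\sup|\ddot y|$. Apply this to $\delta\varphi$ and $\delta r$, which solve

$$\delta\ddot\varphi=-\delta Q,\qquad\delta\ddot r=V\,\delta r+\tilde r\,\delta V.$$

Since $|V|\le CR^2$, we obtain $\Delta\le CR\Delta$. For small $R$ this forces $\Delta=0$, and Theorem 1 is proved. ∎

**Remark (the limit $N\to\infty$).** Apply the argument of (b) without the penalty. The least action of an ordered $N$-path increases to $d(\psi)^2$. The minimizers are collision-free multipeakon solutions with a uniform Lipschitz bound. A subsequence of them converges strongly in $L^2(0,1;H^1)$ to a minimizer for $\psi$.

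## 5. Proof of Theorem 3

Now $M=\mathbb R$ and $G=\frac12e^{-|x|}$. The Hamiltonian of (HJ) is

$$H(x,p)=K(x)p\cdot p=\max_{u\in H^1}\Big\{\sum_ip_iu(x_i)-\tfrac14\|u\|^2\Big\}.\tag{5.1}$$

Reversing and concatenating paths shows that $d_N$ is symmetric and satisfies the triangle inequality. By (2.1), $|x-y|_\infty\le d_N(x,y)$. On a time interval of length $t$, the least action is $d_N^2/t$.

### Step 1: a bound independent of $N$

We claim that

$$d_N(x,y)\le9\,|x-y|_1^{1/2}\qquad\text{if }|x-y|_1\le1.\tag{5.2}$$

Put $\sigma=|x-y|_1$, and let $B$ be the union of the intervals with endpoints $x_i,y_i$. Then $|B|\le\sigma$. Let $h$ be the continuous function that vanishes near $-\infty$ and satisfies $h'=1$ on $B$ and $h'=-h$ off $B$. We have $0\le h\le\sigma$ and $\int_{B^c}h=|B|$.

Consider the maps $\phi_t=\mathrm{id}-(2t-t^2)h$. They satisfy $\phi_t'=(1-t)^2$ on $B$ and $1\le\phi_t'\le2$ off $B$. For $t<1$, the field $u=\dot\phi_t\circ\phi_t^{-1}$ has

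$$\|u\|^2=4(1-t)^2\int\Big(h^2\phi_t'+\frac{h'^2}{\phi_t'}\Big)\le4(\sigma^3+\sigma)+12\sigma^2\le20\sigma.$$

Since $\phi_1(x_i)=\phi_1(y_i)$ for every $i$, we get $d_N(x,y)\le2\sqrt{20\sigma}$. This proves (5.2).

It follows that $d_N$ is finite and continuous. Optimal paths exist by Lemma 5, and the minimum in (1.2) is attained.

### Step 2: continuity and part (b)

A minimizer $y$ in (1.2) satisfies $d_N(y,x)^2\le4\omega t$. Hence $w$ extends continuously to $t=0$ with value $g$. Using the minimizer for time $t'$ as a competitor at time $t$ gives the time estimate.

For the space estimate, put $D=d_N(x,x')$. The triangle inequality gives

$$|w(x,t)-w(x',t)|\le\min\Big\{\omega,\ \sqrt{\omega/t}\,D+\frac{D^2}{4t}\Big\}\le\frac54\sqrt{\omega/t}\,D.$$

The last inequality follows by considering the cases $D\le\sqrt{\omega t}$ and $D>\sqrt{\omega t}$. Now apply (5.2).

### Step 3: $w$ is a solution and lies below every supersolution

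Let $g_\varepsilon(x)=\inf_y\{g(y)+|x-y|/\varepsilon\}$. Define

$$w_\varepsilon(x,t)=\inf\Big\{g_\varepsilon(q(0))+\frac14\int_0^t\Big(\|u\|^2+\frac{|e|^2}{\varepsilon}\Big)d\tau:\ \dot q_i=u(\tau,q_i)+e_i,\ q(t)=x\Big\}.$$

This is the value function for the Lagrangian $\frac14(K(q)+\varepsilon)^{-1}\dot q\cdot\dot q$. The matrix $K+\varepsilon$ is bounded, Lipschitz and uniformly positive definite, and $g_\varepsilon$ is bounded and Lipschitz.

The classical theory [BCD, Ba] therefore applies. The function $w_\varepsilon$ is a bounded Lipschitz viscosity solution for the Hamiltonian $H+\varepsilon|p|^2$ with datum $g_\varepsilon$, and it lies below every bounded lower semicontinuous supersolution of that problem. Every supersolution $v$ of (HJ) is such a supersolution. So $w_\varepsilon\le v$.

As $\varepsilon\downarrow0$, the functions $w_\varepsilon$ increase and remain below $w$. For almost optimal controls, $u$ is bounded in $L^2(0,t;H^1)$ and $e\to0$ in $L^2$. Also $g_\varepsilon\to g$ locally uniformly. Lemma 5 then gives $\lim w_\varepsilon\ge w$.

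Thus $w_\varepsilon\uparrow w$, and $w\le v$. Since $w$ is continuous, Dini's theorem makes the convergence locally uniform. By stability of viscosity solutions, $w$ solves (HJ).

### Step 4: $w$ lies above every continuous subsolution

Let $v$ be a continuous subsolution. It suffices to prove

$$v(x,t_1)\le v(y,t_0)+\frac{d_N(y,x)^2}{4(t_1-t_0)}\qquad(0\le t_0<t_1<T).\tag{5.3}$$

The hyperplanes $x_i=x_j$ cut $\mathbb R^N$ into $N!$ open chambers. Suppose first that $x$ and $y$ lie in the same one, which we may take to be $\Omega$.

Sorting the coordinates of a path gives a path in $\overline\Omega$ with the same field and the same endpoints. This is because two absolutely continuous functions have equal derivatives almost everywhere on the set where they agree. By Proposition 6 with $W=0$, some optimal path $(u,q)$ is therefore a collision-free multipeakon. Parametrize it on $[t_0,t_1]$.

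Put $L=2\sup|u_x|$ and $\phi(z,t)=e^{Lt}|z-q(t)|^2/\varepsilon$. Then

$$\phi_t+\sum_iu(t,z_i)\,\partial_i\phi\ge0.$$

By (5.1) and the subsolution property, the continuous function $m(t)=\max_z(v-\phi)(z,t)$ satisfies $m'\le\frac14\|u(t)\|^2$ in the viscosity sense. Hence

$$m(t_1)-m(t_0)\le\frac14\int_{t_0}^{t_1}\|u\|^2\,dt.$$

As $\varepsilon\to0$, we have $m(t)\to v(q(t),t)$, and (5.3) follows. By continuity of $v$ and $d_N$, inequality (5.3) holds whenever $x$ and $y$ lie in a common closed chamber.

For general $x$ and $y$, take an optimal path $q$ on $[t_0,t_1]$ and put $\tau_0=t_0$. Given $\tau_i<t_1$, choose a closed chamber that $q$ visits at a sequence of times strictly decreasing to $\tau_i$. Let $\tau_{i+1}$ be the last time at which $q$ lies in this chamber. Both $q(\tau_i)$ and $q(\tau_{i+1})$ belong to it.

No chamber is chosen twice, so the procedure reaches $t_1$ in at most $N!$ steps. Adding the inequalities for these steps proves (5.3). This completes part (a).

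### Step 5: sharpness

Take $T=\infty$ and $g(x)=g_0(x_2-x_1)$. Here $g_0\le0$ is smooth, equals $0$ on $[-1,\infty)$, and equals $-1$ on $(-\infty,-2]$.

The remaining particles can follow any field at no additional cost. Together with translation invariance, this shows that $w$ depends only on $x_2-x_1$ and $t$. Let $w_0(t)$ be its value on the wall $\{x_1=x_2\}$. Fix $t$ so large that $w_0(t)<0$.

If $x_2-x_1=\sigma>0$ is small, then $w(x,t)<0$. An optimal $y$ therefore has $y_2-y_1<-1$, and an optimal path crosses the wall at some point $z$. By optimality and (3.3),

$$d_N(y,x)=d_N(y,z)+d_N(z,x),\qquad d_N(y,z)\ge2,\qquad d_N(z,x)\ge2\sqrt\sigma.$$

Hence $w(x,t)\ge w_0(t)+2\sqrt\sigma/t$. So no Hölder exponent above $\frac12$ is possible.

Finally, define $\bar w=0$ on $\{x_1\le x_2\}$ and $\bar w=w$ elsewhere. This function is upper semicontinuous, has initial value $g$, and is a subsolution away from the wall.

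If a test function $\phi$ touches $\bar w$ from above on the wall, then $\phi_t=0$ and $\nabla\phi$ is a multiple of $(1,-1,0,\dots,0)$. On the wall this vector lies in the kernel of $K$. So $\bar w$ is a subsolution everywhere. It exceeds $w$ at the points just considered. ∎
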